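\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\PGL}{\mathsf{PGL}}
\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\SO}{\mathsf{SO}}
\DeclareMathOperator{\PO}{\mathsf{PO}}
\DeclareMathOperator{\WH}{WH}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}

\begin{document}

\title{Tameness of quotients by relatively Anosov groups}
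\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the locally symmetric space of a torsion-free relatively Anosov group is diffeomorphic to the interior of a compact manifold with boundary. The same holds for the quotients of its balanced domains of discontinuity in flag manifolds. We also prove tameness, in every dimension, for Margulis spacetimes whose linear holonomy is Anosov, or relatively Anosov with regular unipotent cusps. All three results come from one reduction theorem, which produces semialgebraic fundamental sets. In its proof, horofunctions on the weak hull in paracomplex hyperbolic space replace the nearest point projection to a convex core.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mathsf G$ be a connected, semisimple, linear real Lie group without compact factors, let $\mathsf K\subset\mathsf G$ be a maximal compact subgroup, and let $\Gamma\subset\mathsf G$ be discrete and torsion-free. A manifold is \emph{tame} if it is diffeomorphic to the interior of a compact manifold with (possibly empty) boundary. The manifold $\Gamma\backslash\mathsf G/\mathsf K$ is tame when $\Gamma$ is arithmetic \cite{Rag}, and also when $\mathsf G$ has rank $1$ and $\Gamma$ is geometrically finite \cite{Bow95}. In the second case one can project to the convex core, and so extend the thick-thin decomposition of the core to the whole manifold. In higher rank, Zariski-dense groups of infinite covolume have no useful convex core \cite{KlL,Qui}.

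For the Anosov subgroups of Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, tameness was proved by Kapovich--Leeb \cite{KL18} and Guichard--Kassel--Wienhard \cite{GKW}. Both proofs attach to $\mathsf G/\mathsf K$ a set at infinity that makes the action cocompact. Relatively Anosov subgroups \cite{KL23,Zhu,ZZ} are the higher-rank counterparts of geometrically finite groups, and their cusps destroy this cocompactness. They need not even be relatively Morse \cite{Wang}. As far as we know, the tameness of their locally symmetric spaces has remained open.

The same question arises in affine geometry. Margulis \cite{Mar} found proper affine actions of free groups on $\Rb^3$, and the tameness of their quotients was a long-standing conjecture. It was proved by Choi--Goldman \cite{CG} and Danciger--Gu\'eritaud--Kassel \cite{DGK} when there are no parabolics, and by Choi--Drumm--Goldman \cite{CDG} in general. Abels--Margulis--Soifer \cite{AMS} constructed analogous actions on $\Rb^{2n+1}$ for every odd $n$. For $n>1$, we know of tameness results only for particular families with explicit fundamental domains, due to Smilga \cite{Smi} and Burelle--\v Zager Korenjak \cite{BZK}.

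In this paper we settle the first question, and we settle the second for Anosov linear holonomy and for a class of cusped holonomies. Relatively Anosov groups are always assumed to be non-elementary, and they include the Anosov ones.

\subsection{Symmetric spaces and flag manifolds}

Let $\theta$ be a non-empty symmetric set of simple restricted roots of $\mathsf G$, with parabolic subgroup $\mathsf P_\theta$.

\begin{theoremalpha}\label{thmA}
If $\Gamma\subset\mathsf G$ is torsion-free and relatively $\mathsf P_\theta$-Anosov, then $\Gamma\backslash\mathsf G/\mathsf K$ is tame.
\end{theoremalpha}

Extending \cite{GW}, Kapovich--Leeb--Porti \cite{KLP} associate to every balanced ideal $I$ in the Weyl group a domain of discontinuity $\Omega_I$ in a flag manifold, see Section~\ref{sec:flags}. The quotient of $\Omega_I$ is compact when $\Gamma$ is Anosov. Our second result is the relative version of this fact.

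\begin{theoremalpha}\label{thmB}
Suppose that $\theta$ contains a root of every simple factor of $\mathsf G$. If $\Gamma\subset\mathsf G$ is torsion-free and relatively $\mathsf P_\theta$-Anosov, then $\Gamma\backslash\Omega_I$ is tame for every balanced ideal $I$.
\end{theoremalpha}

\subsection{Margulis spacetimes}

Let $\mathsf P_n\subset\SO(n+1,n)$ be the stabilizer of an isotropic $n$-plane. A unipotent element of $\SO(n+1,n)$ is \emph{regular} if it has a single Jordan block.

\begin{theoremalpha}\label{thmC}
Let $\Gamma\subset\SO(n+1,n)\ltimes\Rb^{2n+1}$ be torsion-free and act properly discontinuously on $\Rb^{2n+1}$. Suppose that
\begin{enumerate}
\item the linear part of $\Gamma$ is faithful, with relatively $\mathsf P_n$-Anosov image, and
\item the stabilizer of each parabolic limit point has a cyclic subgroup of finite index whose generator has regular unipotent linear part.
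\end{enumerate}
Then $\Gamma\backslash\Rb^{2n+1}$ is tame.
\end{theoremalpha}

Condition (2) is empty when the linear part is Anosov. When $n=1$, both conditions hold for every finitely generated $\Gamma$ that is not virtually solvable \cite{FG}. Theorem~\ref{thmC} therefore also gives a new proof of the three-dimensional theorems above. We do not know whether (2) can be removed.

\subsection{The reduction theorem}

In each of these situations there is a compact semialgebraic $\Gamma$-space $Y$, together with disjoint closed subsets $\Th(\xi)\subset Y$, indexed by the limit points $\xi$, on which orbits accumulate. The complement $\Omega$ of their union is usually far from semialgebraic. Theorem~\ref{thm:reduction} says that $\Omega$ nevertheless has a \emph{Siegel set}: an open semialgebraic subset whose translates cover $\Omega$, and which meets only finitely many of them. Tameness then follows from Sard's theorem for semialgebraic functions.

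The idea that makes this work is taken from Wang--Yao--Zhang \cite{WYZ}. They describe the cusps of a relatively Anosov group by horofunctions on a flow space, the weak hull, inside the spacelike unit tangent bundle of paracomplex hyperbolic space. (Other thick-thin decompositions of flow spaces appear in \cite{BCZZ,KO}.) We use their horofunctions to choose a preferred translate of each point of $\Omega$, and their thick-thin decomposition to show that this translate lies in a fixed compact set or in a cusp region. For Theorem~\ref{thmC} we use the decomposition a second time, to cut flow lines into pieces along which the affine holonomy can be computed.

Several other ingredients have known sources. The axioms for the sets $\Th(\xi)$ are abstracted from \cite{KLP}, and our cusp regions are modeled on those of Tukia \cite{Tuk98}. The compactification used for Theorem~\ref{thmA} comes from \cite{GKW}. The use of semialgebraic geometry to prove tameness goes back to \cite{GKW,GGKW2}; see \cite{BKT} for the arithmetic case. The half-spheres used for Theorem~\ref{thmC} appear in \cite{CG} for $n=1$, and in the work of Stecker--Treib \cite{ST} on oriented flags. Following Margulis invariants along flow lines is the method of \cite{GLM,GT}, and the sign of a parabolic element was introduced for $n=1$ in \cite{CD}.

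\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects what we need about relatively Anosov groups and their weak hulls, and Section~\ref{sec:semi} contains two semialgebraic lemmas. The reduction theorem is proved in Section~\ref{sec:reduction}. We deduce Theorems~\ref{thmA} and~\ref{thmB} in Section~\ref{sec:sym}, and Theorem~\ref{thmC} in Section~\ref{sec:affine}.

\section{Relatively Anosov subgroups and their weak hulls}\label{sec:prelim}

This section fixes terminology and states the results on relatively Anosov groups that we use.

\subsection{Convergence groups}

Let $\Gamma$ act on an infinite compact metrizable space $\Lambda$. A sequence in $\Gamma$ is \emph{escaping} if it leaves every finite set. An escaping sequence $(\gamma_k)$ is \emph{collapsing}, with \emph{attracting point} $a$ and \emph{repelling point} $b$, if $\gamma_k\to a$ locally uniformly on $\Lambda\setminus\{b\}$. Then $(\gamma_k^{-1})$ is collapsing with $a$ and $b$ exchanged. The action is a \emph{convergence action} if every escaping sequence has a collapsing subsequence.

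For such an action, an element is \emph{loxodromic} if it has infinite order and two fixed points. A point $x$ is \emph{conical} if it is the repelling point of a collapsing sequence $(\gamma_k)$ for which $\gamma_kx$ converges to a point other than the attracting point. A point $p$ is \emph{parabolic} if its stabilizer $\Gamma_p$ is infinite and has no loxodromic elements. It is \emph{bounded} if, in addition, $\Gamma_p$ acts cocompactly on $\Lambda\setminus\{p\}$. The action is \emph{geometrically finite} if every point is conical or bounded parabolic.

We use three standard facts \cite{Tuk94,Tuk98,Bow99}. Parabolic points are not conical. A geometrically finite action has finitely many orbits of parabolic points. If $(\gamma_k)$ is collapsing and $a\ne b$, then $\gamma_k$ is loxodromic for large $k$, and its attracting and repelling fixed points $\gamma_k^+$ and $\gamma_k^-$ converge to $a$ and $b$.

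\begin{lemma}\label{lem:parabolic}
Let $p$ be parabolic. Then $\gamma_kp\to a$ for every collapsing sequence $(\gamma_k)$ with attracting point $a$. Moreover, every escaping sequence in $\Gamma_p$ is collapsing, with both points equal to $p$.
\end{lemma}

\begin{proof}
The first claim is clear if $p$ is not the repelling point. Otherwise it holds because $p$ is not conical. For the second claim, apply the first to every collapsing subsequence and to its inverse.
\end{proof}

\subsection{Relatively Anosov subgroups}\label{sec:relanosov}

Let $\Fc_{1,d}$ be the space of flags $\xi=([v_\xi],[\phi_\xi])$, where $v_\xi\in\Rb^{d+1}$ and $\phi_\xi\in(\Rb^{d+1})^*$ have norm $1$ and $\phi_\xi(v_\xi)=0$. Two flags $\xi,\eta$ are \emph{transverse} if $\phi_\xi(v_\eta)\phi_\eta(v_\xi)\ne0$. Write $\sigma_1\geq\sigma_2\geq\cdots$ for singular values.

A subgroup $\Gamma\subset\PGL(d+1,\Rb)$ is \emph{projective divergent} if $\sigma_1/\sigma_2\to\infty$ along escaping sequences. Every escaping sequence then has a subsequence for which there are $a,b\in\Fc_{1,d}$ with
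\begin{equation}\label{eq:rankone}
\frac{\gamma_k}{\|\gamma_k\|}\to \pm v_a\otimes\phi_b\quad\text{and}\quad\frac{\gamma_k^{-1}}{\|\gamma_k^{-1}\|}\to \pm v_b\otimes\phi_a~.
\end{equation}
The flags $a$ that arise form the \emph{limit set} $\Lambda$. Suppose that $\Lambda$ is infinite and that its points are pairwise transverse. Then $\Gamma$ acts on $\Lambda$ as a convergence group, and $a,b$ in \eqref{eq:rankone} are the attracting and repelling points. We call $\Gamma$ \emph{relatively projective Anosov} if this action is geometrically finite.

Relatively $\mathsf P_\theta$-Anosov subgroups of $\mathsf G$ are defined in the same way, with the limit set in $\mathsf G/\mathsf P_\theta$. They reduce to the projective case, see \cite[Section~3]{GGKW1} and \cite{ZZ}. Namely, there is an algebraic representation $\varrho:\mathsf G\to\PGL(d+1,\Rb)$ with the following properties. Every relatively $\mathsf P_\theta$-Anosov group is mapped, with finite kernel, onto a relatively projective Anosov group, and the two limit sets are equivariantly identified. The kernel of $\varrho$ is central if $\theta$ meets every simple factor.

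\begin{theorem}[Zhu--Zimmer {\cite[Proposition~1.13, Theorem~8.1]{ZZ}}]\label{thm:ZZ}\
\begin{enumerate}
\item If $\Gamma$ is relatively projective Anosov, $p$ is parabolic and $\gamma\in\Gamma_p$, then all eigenvalues of a lift of $\gamma$ have the same modulus.
\item Let $P\subset\GL(N,\Rb)$ be a discrete group in which all eigenvalues have modulus $1$. Then $P$ is cocompact in its Zariski closure. This closure has the form $\mathsf L\ltimes\mathsf U$, with $\mathsf L$ compact and $\mathsf U$ connected and unipotent.
\end{enumerate}
\end{theorem}

\subsection{Weak hulls and horofunctions}

Let $\Gamma$ be relatively projective Anosov. The paracomplex hyperbolic space $\mathbb H^d_\tau$ is the space of complementary pairs of a line and a hyperplane in $\Rb^{d+1}$. It carries an invariant metric of signature $(d,d)$. A spacelike unit tangent vector $z$ has forward and backward endpoints $z^+,z^-\in\Fc_{1,d}$. The \emph{weak hull} $\WH$ consists of the $z$ with $z^\pm\in\Lambda$, and it is invariant under the geodesic flow $\varphi^t$.

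Wang--Yao--Zhang define a \emph{horofunction} $\Bc_x:\WH\to\Rb$ for each $x\in\Lambda$, by an explicit formula that is continuous in $(x,z)$. We need only the properties below. Let $\Lambda^{(2)}$ be the set of pairs of distinct points of $\Lambda$, and define a continuous additive cocycle by
\[\kappa(\gamma,\xi):=\tfrac12\log\big(\|\gamma v_\xi\|\,\|\phi_\xi\circ\gamma^{-1}\|\big)~.\]

\begin{theorem}[{\cite[Sections 3.5 and 4.1--4.3]{WYZ}}]\label{thm:WYZ}\
\begin{enumerate}
\item The $\Gamma$-action on $\WH$ is properly discontinuous and commutes with the flow. The map $z\mapsto(z^-,z^+,\Bc_{z^+}(z))$ is a double cover of $\Lambda^{(2)}\times\Rb$.
\item $\Bc_{\gamma x}(\gamma z)-\Bc_x(z)=\kappa(\gamma,x)$.
\item $\Bc_{z^\pm}(\varphi^tz)=\Bc_{z^\pm}(z)\pm t$. If $x\notin\{z^+,z^-\}$, then $\Bc_x(\varphi^tz)\to-\infty$ as $|t|\to\infty$.
\item There is an equivariant family of horoballs $H_q=\{\Bc_q>c_q\}$, indexed by the parabolic points $q$, whose closures are pairwise disjoint and locally finite. The action on $\WH^{\rm thick}:=\WH\setminus\bigcup_qH_q$ is cocompact.
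\end{enumerate}
\end{theorem}

Fix a compact set $K_0$ with $\Gamma K_0=\WH^{\rm thick}$, and a finite set $\Pi$ of representatives for the orbits of parabolic points.

\begin{lemma}\label{lem:flow}\
\begin{enumerate}
\item Every flow line meets $\WH^{\rm thick}$. If $z^+$ is not parabolic, then $\varphi^tz\in\WH^{\rm thick}$ for arbitrarily large $t$.
\item If $(\gamma_k)$ is collapsing with repelling point $b$, and $\eta_k\to\eta\ne b$ in $\Lambda$, then $\kappa(\gamma_k,\eta_k)\to+\infty$.
\item Let $K\subset\WH$ be compact. If $z,w\in K$ and $\gamma w=\varphi^tz$, then $\kappa(\gamma,w^\pm)=\pm t+O(1)$, with an error depending only on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A connected set that misses $\WH^{\rm thick}$ lies in a single horoball $H_q$. By Theorem~\ref{thm:WYZ}(3), a forward ray can stay in $H_q$ only if $q=z^+$, and a backward ray only if $q=z^-$.

(2) By \eqref{eq:rankone} and transversality, $\kappa(\gamma_k,\eta_k)=\frac12\log(\|\gamma_k\|\,\|\gamma_k^{-1}\|)+O(1)$.

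(3) We have $\kappa(\gamma,w^\pm)=\Bc_{z^\pm}(\varphi^tz)-\Bc_{w^\pm}(w)=\pm t+\Bc_{z^\pm}(z)-\Bc_{w^\pm}(w)$.
\end{proof}

\section{Semialgebraic tools}\label{sec:semi}

Here we show that Siegel sets imply tameness, and we construct the slices that will handle the cusps. We use freely that sets and maps defined by first order formulas from semialgebraic data are semialgebraic \cite{BCR}.

\subsection{Siegel sets and tameness}

Let a group $\Gamma$ act by semialgebraic homeomorphisms on a semialgebraic set $Z$, and let $O\subset Z$ be open and invariant. We do not assume that $O$ is semialgebraic.

\begin{definition}
A \emph{Siegel set} for $O$ is an open semialgebraic subset $\Sc\subset O$ such that $\Gamma\Sc=O$ and $\{\gamma\in\Gamma:\gamma\Sc\cap\Sc\ne\emptyset\}$ is finite.
\end{definition}

Siegel sets pull back. If $f:Z'\to Z$ is continuous, semialgebraic and equivariant, then $f^{-1}(\Sc)$ is a Siegel set for $f^{-1}(O)$. This remains true if the group acting on $Z'$ maps onto $\Gamma$ with finite kernel.

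\begin{lemma}\label{lem:tame}
Let $Z\subset\Rb^N$ be a smooth semialgebraic submanifold on which a torsion-free group $\Gamma$ acts by semialgebraic diffeomorphisms. If $O\subset Z$ has a Siegel set $\Sc$, then $\Gamma\backslash O$ is a tame manifold.
\end{lemma}

\begin{proof}
Every compact subset of $O$ is covered by finitely many translates of $\Sc$. So the action on $O$ is properly discontinuous, and hence free. Let $F:=\{\gamma:\gamma\Sc\cap\Sc\neq\emptyset\}$.

Since $Z$ is locally closed, $\overline Z\setminus\Sc$ is closed in $\Rb^N$. Every closed semialgebraic set is the zero set of a semialgebraic $C^2$ function \cite[4.22]{vdDM}. Take such a function $\chi_0$ for $\overline Z\setminus\Sc$, and put
\[\chi(x):=\frac{\chi_0(x)^2}{(1+\chi_0(x)^2)(1+|x|^2)}~,\qquad\Phi(x):=\sum_{\gamma\in\Gamma}\chi(\gamma x)\quad(x\in O)~.\]
On $\Sc$, only the terms with $\gamma\in F$ contribute to $\Phi$. Hence $\Phi$ is invariant, positive and $C^2$, and $\Phi|_{\Sc}$ is semialgebraic. In particular, $\Phi$ has finitely many critical values.

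For $\epsilon>0$, the set $\{\Phi\ge\epsilon\}$ is covered by the translates of $\{x\in\overline Z:\chi(x)\ge\epsilon/\#F\}$, which is a compact subset of $\Sc$. So $1/\Phi$ descends to a proper function on $\Gamma\backslash O$ that has no critical points outside a compact set. A fine enough smooth approximation has the same two properties. Its gradient flow identifies $\Gamma\backslash O$ with the interior of a large sublevel set.
\end{proof}

\subsection{Slices}

The next lemma is a semialgebraic case of the slice theorem of Abels \cite{Abe}. We identify $(\mathsf L\ltimes\mathsf U)/\mathsf L$ with the semialgebraic set $\mathsf U$.

\begin{lemma}\label{lem:slice}
Let $\mathsf H=\mathsf L\ltimes\mathsf U$ be a linear group, with $\mathsf L$ compact and $\mathsf U$ connected and unipotent. Let $\mathsf H$ act continuously, semialgebraically and properly on a semialgebraic set $W$. Let $\delta:W\to(0,\infty)$ be continuous and semialgebraic, with $\{\delta\ge r\}$ compact for all $r>0$.
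\begin{enumerate}
\item The function $\widehat\delta(y):=\max_{h\in\mathsf H}\delta(hy)$ is well defined, continuous and semialgebraic.
\item There is a continuous, semialgebraic, $\mathsf H$-equivariant map $\beta:W\to\mathsf H/\mathsf L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $W$ is locally compact. On a compact set $C\subset W$ we have $\delta\ge r$ for some $r>0$. By properness, the $h$ for which $hC$ meets $\{\delta\ge r/2\}$ form a compact set. For $y\in C$, the maximum may be taken over this set, and (1) follows.

(2) We induct on $\dim\mathsf U$, the case $\dim\mathsf U=0$ being trivial. Let $\mathsf H_1:=\mathsf L\ltimes[\mathsf U,\mathsf U]$. Then $E:=\mathsf H/\mathsf H_1=\mathsf U/[\mathsf U,\mathsf U]$ is a vector space. The group $\mathsf H$ acts on it by affine isometries of an $\mathsf L$-invariant Euclidean norm. Set $\psi:=\max\{0,\delta-\widehat\delta/2\}$, and for $y\in W$ and $c\in E$ define
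\[F_y(c):=\max_{h\in\mathsf H}\ \psi(h^{-1}y)\big(1+|c-h\cdot0|^2\big)~.\]
The set of $h$ with $\psi(h^{-1}y)>0$ is non-empty. By the proof of (1), it is relatively compact, locally uniformly in $y$. So $F$ is positive and jointly continuous, and $F_y$ is proper, locally uniformly in $y$. Each $F_y$ is strictly convex, because at each point the maximum is attained by a strictly convex term. Hence $F_y$ has a unique minimizer $\beta_0(y)$, and $\beta_0$ is continuous and semialgebraic. It is equivariant since $F_{hy}(h\cdot c)=F_y(c)$.

The set $W_1:=\beta_0^{-1}(0)$ is closed and $\mathsf H_1$-invariant. By induction there is a continuous, semialgebraic, $\mathsf H_1$-equivariant map $\beta_1:W_1\to\mathsf H_1/\mathsf L$. Put $\beta(y):=h\beta_1(h^{-1}y)$, where $h$ is any element with $h\cdot0=\beta_0(y)$. This does not depend on $h$, so $\beta$ is equivariant. It is continuous and semialgebraic, because $\mathsf U\to E$ has a polynomial section, namely the exponential of a linear section.
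\end{proof}

\section{The reduction theorem}\label{sec:reduction}

In Section~\ref{sec:thickenings} we state the reduction theorem. In Section~\ref{sec:thickthin} we derive it from two lemmas, which together give a thick-thin decomposition of the domain of discontinuity, and then prove these lemmas.

\subsection{Thickenings}\label{sec:thickenings}

Let $\mathsf J\subset\GL(N,\Rb)$ be a semialgebraic group, acting continuously and semialgebraically on a compact semialgebraic subset $Y$ of a Euclidean space. Let $\Gamma\subset\mathsf J$ be discrete. We make two assumptions.
\begin{itemize}
\item There is a homomorphism $\Gamma\to\PGL(d+1,\Rb)$ with finite kernel and relatively projective Anosov image. Through it, $\Gamma$ acts on $\Lambda$ and $\WH$.
\item For each parabolic point $p$, all eigenvalues of the elements of $\Gamma_p\subset\GL(N,\Rb)$ have modulus $1$.
\end{itemize}
Let $\mathsf H_p$ be the intersection of $\mathsf J$ with the Zariski closure of $\Gamma_p$. Since $\mathsf J$ has finite index in its own Zariski closure, Theorem~\ref{thm:ZZ}(2) shows that $\mathsf H_p=\mathsf L_p\ltimes\mathsf U_p$ is as in Lemma~\ref{lem:slice}, and that $\Gamma_p$ is cocompact in $\mathsf H_p$.

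For $\Tc\subset\Lambda\times Y$ and $\xi\in\Lambda$, write $\Th(\xi):=\{y:(\xi,y)\in\Tc\}$. For $Q\subset\Lambda$, write $\Th(Q):=\bigcup_{\xi\in Q}\Th(\xi)$.

\begin{definition}
A \emph{balanced thickening} is a closed $\Gamma$-invariant set $\Tc\subset\Lambda\times Y$ with the following properties.
\begin{enumerate}
\item[(T1)] The sets $\Th(\xi)$ are non-empty and pairwise disjoint.
\item[(T2)] If $(\gamma_k)$ is collapsing with attracting point $a$ and repelling point $b$, and $y_k\to y\notin\Th(b)$, then all accumulation points of $(\gamma_ky_k)$ lie in $\Th(a)$.
\item[(T3)] For each parabolic point $p$, the set $\Th(p)$ is semialgebraic and $\mathsf H_p$-invariant.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:reduction}
For every balanced thickening, the open set $\Omega:=Y\setminus\Th(\Lambda)$ has a Siegel set.
\end{theorem}

\subsection{The thick-thin decomposition of $\Omega$}\label{sec:thickthin}

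By (T2), $\Gamma$ acts properly discontinuously on $\Omega$. Let $p\in\Pi$ and $Y_p:=Y\setminus\Th(p)$. By (T2) and Lemma~\ref{lem:parabolic}, $\Gamma_p$ acts properly discontinuously on $Y_p$. Since $\Gamma_p$ is cocompact in $\mathsf H_p$, the action of $\mathsf H_p$ on $Y_p$ is proper.

Apply Lemma~\ref{lem:slice} to $W=Y_p$ and $\delta_p:=\dist(\cdot,\Th(p))$. We obtain an $\mathsf H_p$-invariant function $\widehat\delta_p$ and an equivariant map $\beta_p:Y_p\to\mathsf H_p/\mathsf L_p$. For $r>0$, the \emph{cusp region} at $p$ is
\[N_p(r):=\{y\in Y_p:\widehat\delta_p(y)<r\}~.\]
It is open, semialgebraic and $\mathsf H_p$-invariant. Its complement in $Y_p$ is $\mathsf H_p\cdot\{\delta_p\ge r\}$, so $\Gamma_p$ acts cocompactly on this complement.

\begin{lemma}\label{lem:thin}
For all small $r>0$ and all $p,q\in\Pi$, the following hold.
\begin{enumerate}
\item $N_p(r)\subset\Omega$.
\item If $\gamma N_p(r)$ meets $N_q(r)$, then $p=q$ and $\gamma\in\Gamma_p$.
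\item If $C\subset\Omega$ is compact, the $\gamma$ for which $\gamma C$ meets $N_p(r)$ lie in finitely many cosets $\Gamma_p\gamma$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:thick}
For every $r>0$ there is a compact set $C\subset\Omega$ such that $\Omega\subset\Gamma C\cup\bigcup_{p\in\Pi}\Gamma N_p(r)$.
\end{lemma}

We first deduce the theorem from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Take $r$ as in Lemma~\ref{lem:thin} and $C$ as in Lemma~\ref{lem:thick}. Let $\Sc_0\supset C$ be a finite union of open balls of $Y$ whose closures lie in $\Omega$. For $p\in\Pi$, choose an open, relatively compact, semialgebraic set $B_p\subset\mathsf H_p/\mathsf L_p$ whose $\Gamma_p$-translates cover $\mathsf H_p/\mathsf L_p$. Put
\[\Sc_p:=N_p(r)\cap\beta_p^{-1}(B_p)\quad\text{and}\quad\Sc:=\Sc_0\cup\bigcup_{p\in\Pi}\Sc_p~.\]
Then $\Sc$ is open and semialgebraic. Since $\Gamma_p\Sc_p=N_p(r)$, we have $\Gamma\Sc=\Omega$.

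It remains to count the $\gamma$ for which $\gamma\Sc$ meets $\Sc$. By proper discontinuity, $\gamma\Sc_0$ meets $\Sc_0$ for only finitely many $\gamma$. If $\gamma\Sc_p$ meets $\Sc_q$, then $p=q$, $\gamma\in\Gamma_p$ and $\gamma B_p$ meets $B_p$. This leaves finitely many $\gamma$, since $\Gamma_p$ acts properly on $\mathsf H_p/\mathsf L_p$. Finally, suppose that $\gamma\Sc_0$ meets $\Sc_p$. By Lemma~\ref{lem:thin}(3), $\gamma=hg$, where $h\in\Gamma_p$ and $g$ lies in a fixed finite set. The set $\beta_p(g\overline{\Sc_0})$ is compact, and its image under $h$ meets $B_p$. So there are finitely many possibilities for $h$. The remaining case follows by taking inverses.
\end{proof}

\subsubsection{The proof of Lemma~\ref{lem:thin}}

For $p\in\Pi$, fix a compact set $Q_p\subset\Lambda\setminus\{p\}$ whose $\Gamma_p$-translates cover $\Lambda\setminus\{p\}$.

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
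(1) The set $\Th(Q_p)$ is a compact subset of $Y_p$. Take $r$ so small that $\widehat\delta_p>r$ on it. By invariance, $\widehat\delta_p>r$ on $\Th(\Lambda\setminus\{p\})$.

(2) Suppose that this fails for arbitrarily small $r$. Then there are $p,q\in\Pi$, points $y_k\in N_p(1/k)$, and elements $\gamma_k$ with $\gamma_ky_k\in N_q(1/k)$ and $\gamma_kp\ne q$. Multiply $\gamma_k$ on the left by an element of $\Gamma_q$ and on the right by an element of $\Gamma_p$, and change $y_k$ accordingly. In this way we arrange that $\gamma_kp\in Q_q$ and $\gamma_k^{-1}q\in Q_p$. After passing to a subsequence, $y_k\to y\in\Th(p)$ and $\gamma_ky_k\to y'\in\Th(q)$.

If $\gamma_k=\gamma$ infinitely often, then $y'\in\Th(\gamma p)\cap\Th(q)$, contrary to (T1). So we may assume that $(\gamma_k)$ is collapsing, with attracting point $a$ and repelling point $b$. Lemma~\ref{lem:parabolic} gives $a=\lim\gamma_kp\ne q$ and $b=\lim\gamma_k^{-1}q\ne p$. Thus $y\notin\Th(b)$, and (T2) gives $y'\in\Th(a)\cap\Th(q)$. This again contradicts (T1).

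(3) Suppose that $y_k\in C$ and $\gamma_ky_k\in N_p(r)$, where the cosets $\Gamma_p\gamma_k$ are distinct. We may assume that $\gamma_k^{-1}p$ converges to some $b$. Pick $\eta\ne b$ in $\Lambda$. For large $k$ we have $\gamma_k\eta\ne p$, so we can choose the coset representatives with $\gamma_k\eta\in Q_p$. Pass to a collapsing subsequence. Its repelling point is $b$ by Lemma~\ref{lem:parabolic}, so its attracting point is $a=\lim\gamma_k\eta\in Q_p$. By (T2), the sequence $(\gamma_ky_k)$ accumulates in $\Th(Q_p)$, where $\widehat\delta_p>r$. This contradicts $\gamma_ky_k\in N_p(r)$.
\end{proof}

\subsubsection{The proof of Lemma~\ref{lem:thick}}

Fix a metric on $\Lambda\times Y$, and let $\sep(\eta,y)$ be the distance from $(\eta,y)$ to $\Tc$. This function is continuous, and it vanishes exactly when $y\in\Th(\eta)$. By (T1) and compactness, there is $\epsilon>0$ such that
\begin{enumerate}
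\item[(a)] $\sep(z^-,y)>\epsilon$ for all $z\in K_0$ and all $y\in\Th(z^+)$, and
\item[(b)] for every $y\in Y$ there is $\eta\in\Lambda$ with $\sep(\eta,y)>\epsilon$.
\end{enumerate}

We call $(\eta,y)\in\Lambda\times\Omega$ \emph{reduced} if $\sep(\eta,y)\ge\epsilon$, and $\kappa(\gamma,\eta)\le0$ for every $\gamma$ with $\sep(\gamma\eta,\gamma y)\ge\epsilon$.

To explain the definition, fix $z_0\in\WH$. By Theorem~\ref{thm:WYZ}(2), $\Bc_\eta(\gamma^{-1}z_0)=-\kappa(\gamma,\eta)+O(1)$. So among the orbit points from which $\eta$ and $y$ appear separated, we select the one farthest from $\eta$ as measured by $\Bc_\eta$. This is our substitute for projecting $y$ to a convex core.

\begin{lemma}\label{lem:reduced}
Every point of $\Omega$ has a translate that belongs to a reduced pair.
\end{lemma}

\begin{proof}
Given $y\in\Omega$, choose $\eta$ as in (b). The set $S:=\{\gamma:\sep(\gamma\eta,\gamma y)\ge\epsilon\}$ contains the identity. Let $(\gamma_k)$ be a collapsing sequence in $S$ with attracting point $a$, along which $\gamma_k\eta\to c$ and $\gamma_ky\to y'$. Then $y'\in\Th(a)$ by (T2), while $\sep(c,y')\ge\epsilon$. So $c\ne a$. Lemma~\ref{lem:flow}(2), applied to $(\gamma_k^{-1})$, gives
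\[\kappa(\gamma_k,\eta)=-\kappa(\gamma_k^{-1},\gamma_k\eta)\to-\infty~.\]
Hence $\kappa(\cdot,\eta)$ attains its maximum on $S$, say at $\gamma$. By the cocycle identity, $(\gamma\eta,\gamma y)$ is reduced.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thick}]
Suppose that the lemma fails, and exhaust $\Omega$ by compact sets. We obtain points $y_k\in\Omega$, lying outside all translates of the regions $N_p(r)$, such that
\begin{equation}\label{eq:escape}
\text{no sequence }(g_ky_k)\text{ with }g_k\in\Gamma\text{ has an accumulation point in }\Omega~.
\end{equation}
By Lemma~\ref{lem:reduced}, we may assume that $y_k$ belongs to a reduced pair $(\eta_k,y_k)$, and that these pairs converge to $(\eta,y)$. By \eqref{eq:escape}, $y\in\Th(\xi)$ for some $\xi\in\Lambda$. Since $\sep(\eta,y)\ge\epsilon$, we have $\xi\ne\eta$. In each of two cases we show that $(\eta_k,y_k)$ is not reduced for large $k$.

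{\bf Case 1. $\xi$ is not parabolic.} Choose $z\in\WH$ with $z^-=\eta$ and $z^+=\xi$. By Lemma~\ref{lem:flow}(1), there are $t_j\to+\infty$ and $g_j\in\Gamma$ with $g_j\varphi^{t_j}z\in K_0$. Then $\sep(g_j\eta,g_jy)>\epsilon$ by (a). By Lemma~\ref{lem:flow}(3),
\[\kappa(g_j,\eta)=-\kappa(g_j^{-1},g_j\eta)=t_j+O(1)~.\]
Fix $j$ with $\kappa(g_j,\eta)>0$. For large $k$, both strict inequalities also hold for $(\eta_k,y_k)$. So this pair is not reduced.

{\bf Case 2. $\xi$ is parabolic.} Choose $g$ with $g\xi=p\in\Pi$. Since $gy_k\in Y_p\setminus N_p(r)$, there are $h_k\in\Gamma_p$ such that $h_kgy_k\to y'\in Y_p$ along a subsequence. The sequence $(h_k)$ is escaping, because $gy_k\to gy\in\Th(p)$. Now $g\eta\ne p$, so Lemma~\ref{lem:parabolic} and Lemma~\ref{lem:flow}(2) give
\[h_kg\eta_k\to p\quad\text{and}\quad\kappa(h_kg,\eta_k)\to+\infty~.\]
By \eqref{eq:escape}, $y'\in\Th(\xi')$ for some $\xi'$, and $\xi'\ne p$ since $y'\in Y_p$. A flow line from $p$ to $\xi'$ meets $\WH^{\rm thick}$, so (a) provides $g'\in\Gamma$ with $\sep(g'p,g'y')>\epsilon$. For large $k$, the element $\gamma:=g'h_kg$ satisfies $\sep(\gamma\eta_k,\gamma y_k)>\epsilon$ and $\kappa(\gamma,\eta_k)>0$. So $(\eta_k,y_k)$ is not reduced.
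\end{proof}

\section{Symmetric spaces and flag manifolds}\label{sec:sym}

We now prove Theorems~\ref{thmA} and~\ref{thmB}. Let $\varrho$ be the representation from Section~\ref{sec:relanosov}. We regard $\PGL(d+1,\Rb)$ as a linear algebraic group through its action by conjugation on the algebra $\mathsf M$ of $(d+1)\times(d+1)$ matrices. By Theorem~\ref{thm:ZZ}(1), $\varrho(\Gamma)$ then satisfies the assumptions of Section~\ref{sec:thickenings}.

\subsection{Symmetric spaces}

The form $(A,B)\mapsto\tr(AB)$ on $\mathsf M$ is positive definite on symmetric matrices. It is negative definite on the space $\mathfrak{so}$ of antisymmetric matrices. So the largest dimension of a negative semidefinite subspace is $m:=\dim\mathfrak{so}$.

Let $Y$ be the set of negative semidefinite $m$-dimensional subspaces of $\mathsf M$. It is a compact semialgebraic set, on which $\mathsf J:=\PGL(d+1,\Rb)$ acts. For $\xi\in\Lambda$, the matrix $E_\xi:=v_\xi\otimes\phi_\xi$ is isotropic, and
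\[\tr(E_\xi E_\eta)=\phi_\xi(v_\eta)\phi_\eta(v_\xi)~.\]
Following \cite{GKW}, set $\Th(\xi):=\{W\in Y:E_\xi\in W\}$.

\begin{lemma}\label{lem:symthick}
These sets form a balanced thickening for $\varrho(\Gamma)$.
\end{lemma}

\begin{proof}
Closedness and invariance are clear. The stabilizer of $p$ in $\mathsf J$ is algebraic, so it contains $\mathsf H_p$, and (T3) follows. Each $\Th(\xi)$ is non-empty by Witt's theorem. Two isotropic vectors in a semidefinite subspace are orthogonal, so transversality gives (T1).

For (T2), let $W_k\to W\notin\Th(b)$. The subspace $W+\Rb E_b$ has dimension $m+1$, so it is not negative semidefinite. Hence $\tr(AE_b)\ne0$ for some $A\in W$. Choose $A_k\in W_k$ converging to $A$. By \eqref{eq:rankone}, up to sign,
\[\frac{\gamma_kA_k\gamma_k^{-1}}{\|\gamma_k\|\,\|\gamma_k^{-1}\|}\to\phi_b(Av_b)\,E_a=\tr(AE_b)\,E_a~.\]
So every accumulation point of $(\gamma_kW_k)$ contains $E_a$.
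\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Realize $\mathsf G$ as a group of matrices stable under transposition, with $\mathsf K$ its orthogonal part. Then $\mathsf G/\mathsf K$ is the smooth semialgebraic submanifold $\{gg^T:g\in\mathsf G\}$. After conjugating $\varrho$, we have $\varrho(\mathsf K)\subset\PO(d+1)$. So the map
\[f:\mathsf G/\mathsf K\to Y~,\qquad g\mathsf K\mapsto\varrho(g)\,\mathfrak{so}\,\varrho(g)^{-1}\]
is well defined, continuous, semialgebraic and equivariant. Its values are negative definite subspaces, so they lie in $\Omega$. Pull back by $f$ the Siegel set given by Theorem~\ref{thm:reduction}, and apply Lemma~\ref{lem:tame}.
\end{proof}

\subsection{Flag manifolds}\label{sec:flags}

Let $\mathsf W$ be the Weyl group and $w_0$ its longest element. Let $Y=\mathsf G/\mathsf Q$, where $\mathsf Q$ is a standard parabolic subgroup. A \emph{balanced ideal} is a lower set $I\subset\mathsf W$ for the Bruhat order such that $w_0I=\mathsf W\setminus I$. It is required to be left-invariant under the Weyl group of $\mathsf P_\theta$ and right-invariant under that of $\mathsf Q$. For $\xi=g\mathsf P_\theta$, set
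\[\Th(\xi):=\bigcup_{w\in I}g\mathsf P_\theta w\mathsf Q/\mathsf Q~,\qquad\text{and put}\qquad\Omega_I:=Y\setminus\Th(\Lambda)~.\]

We use the following results of \cite[Sections 3 and 6]{KLP}. The set of pairs $(\xi,y)$ with $y\in\Th(\xi)$ is closed. Transverse flags have disjoint thickenings. Finally, let $(g_k)$ be a $\mathsf P_\theta$-divergent sequence with attracting flag $a$ and repelling flag $b$. If $y_k\to y$ and $g_ky_k\to y'$, then $y\in\Th(b)$ or $y'\in\Th(a)$.

\begin{proof}[Proof of Theorem~\ref{thmB}]
The kernel of $\varrho$ is central, so $\mathsf J:=\varrho(\mathsf G)$ acts on $Y$. The results just quoted give (T1) and (T2). The set $\Th(p)$ is a finite union of orbits of the parabolic subgroup that fixes $p$, and this subgroup contains $\mathsf H_p$. This gives (T3). Now apply Theorem~\ref{thm:reduction} and Lemma~\ref{lem:tame}.
\end{proof}

\section{Margulis spacetimes}\label{sec:affine}

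In this section we prove Theorem~\ref{thmC}. Section~\ref{sec:sign} fixes a sign. Section~\ref{sec:segments} reduces the theorem to an estimate for the affine holonomy along flow lines, and Section~\ref{sec:drift} proves that estimate.

Let $V=\Rb^{2n+1}$, with an orientation, a form $\langle\cdot,\cdot\rangle$ of signature $(n+1,n)$, and a compatible Euclidean norm $|\cdot|$. We write $\dot\gamma$ for the linear part of $\gamma\in\Gamma$. Hypothesis (1) says that $\gamma\mapsto\wedge^n\dot\gamma$ has relatively projective Anosov image, and we use the weak hull of this image. The limit set $\Lambda$ is identified with a set of isotropic $n$-planes, with $\xi\cap\eta^\perp=0$ for $\xi\ne\eta$.

Let $(\gamma_k)$ be collapsing with repelling point $b$. The $n$ largest singular values of $\dot\gamma_k$ tend to infinity, and the span of the other $n+1$ singular directions tends to $b^\perp$. Therefore
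\begin{equation}\label{eq:expand}
\big\|(\dot\gamma_k|_{\xi_k})^{-1}\big\|\to0\quad\text{whenever}\quad\xi_k\to\xi\ne b\text{ in }\Lambda~.
\end{equation}

\subsection{The sign of the Margulis invariant}\label{sec:sign}

For distinct $\xi,\eta\in\Lambda$, the line $\xi^\perp\cap\eta^\perp$ is spacelike. Let $\nu(\xi,\eta)$ be the vector on it with $\langle\nu,\nu\rangle=1$ for which $(e_1,\dots,e_n,\nu,f_1,\dots,f_n)$ is positively oriented. Here $(e_i)$ is any basis of $\xi$, and $(f_i)$ is the dual basis of $\eta$. The map $\nu$ is continuous and $\SO(n+1,n)$-equivariant, and
\[\nu(\eta,\xi)=(-1)^n\nu(\xi,\eta)~.\]
The isotropic $n$-planes transverse to $\xi$ form a connected set, so the class of $\nu(\xi,\eta)$ modulo $\xi$ does not depend on $\eta$. Hence $\lambda_\xi:=\langle\cdot,\nu(\xi,\eta)\rangle$ is a well-defined linear form on $\xi^\perp$, with kernel $\xi$.

Let $g\in\Gamma$ be loxodromic. By \eqref{eq:expand}, the powers of $\dot g$ expand $g^+$ and contract $g^-$ exponentially. Also, $\dot g$ fixes $\nu_g:=\nu(g^+,g^-)$. So $g$ preserves an affine line $\ell_g$ parallel to $\nu_g$. It translates this line by the \emph{Margulis invariant}
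\[\alpha(g):=\langle gy-y,\nu_g\rangle~,\]
which is independent of $y\in V$. By properness, $\alpha(g)\ne0$. The next lemma is due to Margulis \cite{Mar} and Abels--Margulis--Soifer \cite{AMS}; we include the argument for convenience.

\begin{lemma}\label{lem:sign}
All loxodromic elements of $\Gamma$ have Margulis invariants of the same sign, and $n$ is odd.
\end{lemma}

\begin{proof}
Suppose that $\alpha(g)\alpha(h)<0$. Comparing with a third loxodromic element if necessary, we may assume that $g^-\ne h^+$. The affine subspaces $\ell_g+g^-$ and $\ell_h+h^+$ meet in a line $y_0+\Rb\nu$, where $\nu=\nu(h^+,g^-)$. Moreover, $\nu\equiv\nu_h$ modulo $h^+$, and $\nu\equiv\nu_g$ modulo $g^-$.

For $k\geq1$, put $y:=y_0+k\alpha(h)\nu$ and $j:=\lfloor k|\alpha(h)/\alpha(g)|\rfloor$. Then $h^{-k}y$ and $g^jy$ stay bounded as $k\to\infty$. Indeed, their components along the axes are bounded by the choice of $j$, and their other components have size $O(k)$ before being contracted exponentially. On the other hand, $g^jh^k$ is escaping, since it converges to $g^+$ on $\Lambda\setminus\{h^-\}$. This contradicts properness.

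Finally, $\alpha(g^{-1})=(-1)^{n+1}\alpha(g)$, so $n$ is odd.
\end{proof}

From now on we orient $V$ so that all Margulis invariants are positive.

\subsection{Holonomy along flow lines}\label{sec:segments}

Each $z\in\WH$ determines a splitting $V=z^+\oplus\Rb\nu_z\oplus z^-$, where $\nu_z:=\nu(z^+,z^-)$. We write $(y^+,y^0,y^-)$ for the corresponding coordinates.

Let $K\subset\WH$ be a compact set containing $K_0$. A \emph{$K$-segment} is a triple $\mathbf s=(z,t,\gamma)$, with $z\in K$, $t\ge0$ and $\gamma\in\Gamma$, such that $w:=\gamma^{-1}\varphi^tz\in K$. Use the coordinates at $w$ in the source and those at $z$ in the target. Then $\gamma$ takes the form
\begin{equation}\label{eq:normalform}
\gamma(y^+,y^0,y^-)=\big(A(y^++u),\ y^0+\alpha,\ By^-+u'\big)~,
\end{equation}
where $A:w^+\to z^+$ and $B:w^-\to z^-$ are restrictions of $\dot\gamma$. We define the \emph{drift} and the \emph{error} of $\mathbf s$ by
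\[\alpha(\mathbf s):=\alpha\quad\text{and}\quad e(\mathbf s):=1+|u|+|u'|~.\]
By compactness of $K$, the coordinate projections are uniformly bounded. In particular, drift and error are bounded when $\gamma$ ranges over a finite set.

A sequence of $K$-segments $\mathbf s_k=(z_k,t_k,\gamma_k)$ is \emph{escaping} if $(\gamma_k)$ is. By proper discontinuity and Lemma~\ref{lem:flow}(3), this happens if and only if $t_k\to\infty$. We write $A_k,B_k,u_k,u_k',\alpha_k,e_k$ for the data of $\mathbf s_k$.

\begin{lemma}\label{lem:segments}
An escaping sequence of $K$-segments has a subsequence along which the following hold: $z_k\to z$ and $w_k\to w$; the sequence $(\gamma_k)$ is collapsing with attracting point $z^+$ and repelling point $w^-$; and $\|A_k^{-1}\|,\|B_k\|\to0$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $z_k$ and $w_k$ converge and $(\gamma_k)$ is collapsing, with attracting point $a$ and repelling point $b$. By Lemma~\ref{lem:flow}(3), $\kappa(\gamma_k,w_k^-)\to-\infty$. So $b=w^-$ by Lemma~\ref{lem:flow}(2). Then $w^+\ne b$, and hence $a=\lim\gamma_kw_k^+=z^+$. Now apply \eqref{eq:expand} to $\gamma_k$ on $w_k^+$, and to $\gamma_k^{-1}$ on $z_k^-$.
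\end{proof}

The main estimate says that the drift dominates the error.

\begin{proposition}\label{prop:drift}
Along every escaping sequence of $K$-segments, $\alpha_k/e_k\to+\infty$.
\end{proposition}

We first prove Theorem~\ref{thmC} assuming this proposition.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\mathsf J:=\SO(n+1,n)\ltimes V\subset\GL(V\oplus\Rb)$. By hypothesis (2), the assumptions of Section~\ref{sec:thickenings} hold. Let $Y$ be the closed ball of rays in $V\times[0,\infty)$. It is the union of $V$ and the sphere of directions $\Rb_{>0}v$. Define
\[\Th(\xi):=\{\Rb_{>0}v:\ v\in\xi^\perp\setminus\{0\},\ \lambda_\xi(v)\ge0\}~.\]
These half-spheres form a closed invariant family, and (T3) holds. If $\xi\ne\eta$, then $\xi^\perp\cap\eta^\perp$ is a line, and $\lambda_\xi=-\lambda_\eta$ on it because $n$ is odd. This gives (T1). Since $V\subset\Omega$, Theorem~\ref{thm:reduction} and Lemma~\ref{lem:tame} will finish the proof once we verify (T2).

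Let $(\gamma_k)$ be collapsing with attracting point $a$ and repelling point $b$, and let $y_k\to y\notin\Th(b)$. We may pass to subsequences freely. Since $V$ is dense in $Y$, we may also assume that $y_k\in V$.

We first realize the $\gamma_k$ by segments. Pick $\xi\ne b$ and $\eta\ne a$ in $\Lambda$. For large $k$, the pairs $(\eta,\gamma_k\xi)$ and $(\gamma_k^{-1}\eta,\xi)$ stay in a compact subset of $\Lambda^{(2)}$. By Theorem~\ref{thm:WYZ}(1), there is a compact set $K\supset K_0$ that meets all flow lines with these endpoints. Choose $z_k\in K$ with $(z_k^-,z_k^+)=(\eta,\gamma_k\xi)$, and choose $t_k\in\Rb$ with $w_k:=\gamma_k^{-1}\varphi^{t_k}z_k\in K$. By Lemma~\ref{lem:flow}, $t_k=\kappa(\gamma_k,\xi)+O(1)\to+\infty$. So we have an escaping sequence of $K$-segments. We may assume that $z_k\to z$ and $w_k\to w$, with $z^+=a$ and $w^-=b$.

Put $x_k:=\gamma_ky_k$. We use the coordinates at $w_k$ for $y_k$, and those at $z_k$ for $x_k$. It suffices to show that
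\[|x_k|\to\infty~,\qquad x_k^-=o(|x_k|)~,\qquad\liminf x_k^0/|x_k|\ge0~.\]
By Proposition~\ref{prop:drift}, $\alpha_k\to+\infty$, and $u_k$ and $u_k'$ are $o(\alpha_k)$.

{\bf Case 1. $|y_k|=o(\alpha_k)$.} By \eqref{eq:normalform}, $x_k^0/\alpha_k\to1$ and $x_k^-=o(\alpha_k)$, as required.

{\bf Case 2. $|y_k|\ge c\alpha_k$ for some $c>0$.} Then $y_k/|y_k|$ converges to a vector $v$ whose direction is not in $\Th(b)$. By \eqref{eq:normalform}, $x_k^-=o(|y_k|)$ and $x_k^0=O(|y_k|)$. Write $v$ in the coordinates at $w$. If $v^+\ne0$, then $|x_k^+|/|y_k|\to\infty$, and we are done. If $v^+=0$, then $v\in b^\perp$, so $\lambda_b(v)<0$. But $\lambda_b(v)=-v^0$. Hence $x_k^0\ge y_k^0\ge\frac12v^0|y_k|>0$ for large $k$, and we are done again.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:drift}}\label{sec:drift}

We need a lower bound that holds for all segments, and a sharper estimate for segments that cross a single horoball.

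\begin{lemma}\label{lem:lower}
There is $C>0$ such that $\alpha(\mathbf s)\ge-Ce(\mathbf s)$ for every $K$-segment $\mathbf s$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of $K$-segments with $\alpha_k/e_k\to-\infty$. It is escaping, so we may assume the conclusion of Lemma~\ref{lem:segments}. Choose $f\in\Gamma$ with $f^{-1}w^-\ne z^+$. For large $k$, the element $g_k:=\gamma_kf$ is loxodromic, and $(g_k^+,g_k^-)\to(z^+,f^{-1}w^-)$. So the vectors $\nu_{g_k}$ converge, and $\langle\nu_{z_k},\nu_{g_k}\rangle\to1$.

By \eqref{eq:normalform}, $\gamma_k(-u_k)=\alpha_k\nu_{z_k}+u_k'$. We compute the Margulis invariant of $g_k$ at the point $f^{-1}(-u_k)$, which has norm $O(e_k)$. This gives
\[\alpha(g_k)=\alpha_k\langle\nu_{z_k},\nu_{g_k}\rangle+O(e_k)~.\]
The right side is negative for large $k$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:cusp}
Let $p\in\Pi$ and let $F\subset\Gamma$ be finite. If $(\mathbf s_k)$ is an escaping sequence of $K$-segments with $\gamma_k\in F\Gamma_pF$, then $\alpha_k/e_k\to+\infty$.
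\end{lemma}

\begin{proof}
Let $g$ generate the cyclic subgroup of $\Gamma_p$ given by hypothesis (2). View $g$ as a unipotent automorphism of $\widehat V:=V\oplus\Rb$, with the affine space identified with $V\times\{1\}$. Let $N:=\log g$.

By properness, $g$ has no fixed point in the affine space, so $\ker N\subset V$. As $\dot g$ is regular, $\ker N$ is a line. Thus $N$ has a single Jordan block, of size $2n+2$, and the origin $o=(0,1)$ is a cyclic vector. There is exactly one $N$-invariant subspace of each dimension. It follows that $p=N^{n+2}\widehat V$ and $p^\perp=N^{n+1}\widehat V$.

The classical Pad\'e approximant of type $(n+1,n)$ to the exponential is given by
\[P(x)=\sum_{j=0}^{n+1}\binom{n+1}{j}\frac{(2n+1-j)!}{(2n+1)!}\,x^j~,\qquad Q(x)=\sum_{j=0}^{n}\binom{n}{j}\frac{(2n+1-j)!}{(2n+1)!}\,(-x)^j~.\]
These polynomials satisfy $e^xQ(x)\equiv P(x)$ modulo $x^{2n+2}$. For $m\in\mathbb Z$, the point $y_m:=Q(mN)o$ lies in the affine space, and $g^my_m=P(mN)o$. Hence, as $|m|\to\infty$,
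\[|y_m|=O(|m|^n)\quad\text{and}\quad g^my_m=m^{n+1}v+O(|m|^n)~,\]
where $v:=\frac{n!}{(2n+1)!}N^{n+1}o\in p^\perp\setminus p$.

After passing to a subsequence, $\gamma_k=fg^{m_k}f'$, with $f,f'$ fixed and $|m_k|\to\infty$. We may also assume the conclusion of Lemma~\ref{lem:segments}. The attracting point is then $z^+=fp$. Put $x_k:=f'^{-1}y_{m_k}$ and $v':=\dot fv\in(z^+)^\perp\setminus z^+$, so that
\[|x_k|=O(|m_k|^n)\quad\text{and}\quad\gamma_kx_k=m_k^{n+1}v'+O(|m_k|^n)~.\]
In the coordinates at $z_k$, we have $v'^-\to0$ and $v'^0\to\lambda_{z^+}(v')\ne0$. Now \eqref{eq:normalform} gives
\begin{align*}
\alpha_k&=(\gamma_kx_k)^0-x_k^0=\big(\lambda_{z^+}(v')+o(1)\big)m_k^{n+1}~,\\
u_k'&=(\gamma_kx_k)^--B_kx_k^-=o(m_k^{n+1})~,\\
u_k&=A_k^{-1}(\gamma_kx_k)^+-x_k^+=o(m_k^{n+1})~.
\end{align*}
So $|\alpha_k|/e_k\to\infty$. By Lemma~\ref{lem:lower}, $\alpha_k$ is positive for large $k$.
\end{proof}

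It remains to assemble these estimates using the thick-thin decomposition of $\WH$.

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
{\bf Step 1. Cutting a segment into pieces.} Let $\mathbf s=(z,t,\gamma)$ be a $K$-segment with $t>0$. Define times $0=\tau_0<\dots<\tau_M=t$ as follows. If $t\le\tau_i+1$, put $\tau_{i+1}:=t$. Otherwise, let $\tau_{i+1}$ be the least $\tau\ge\tau_i+1$ with $\varphi^\tau z\in\Gamma K$. Choose $h_i\in\Gamma$ with $h_i^{-1}\varphi^{\tau_i}z\in K$, where $h_0=1$ and $h_M=\gamma$. The \emph{pieces} of $\mathbf s$ are the $K$-segments
\[\mathbf s^i:=\big(h_i^{-1}\varphi^{\tau_i}z,\ \tau_{i+1}-\tau_i,\ h_i^{-1}h_{i+1}\big)~,\qquad0\le i<M~.\]
Any run of consecutive pieces concatenates to a $K$-segment.

We claim that there is a finite set $F\subset\Gamma$, depending only on $K$, such that
\begin{equation}\label{eq:pieces}
h_i^{-1}h_{i+1}\in F\cup\bigcup_{p\in\Pi}F\Gamma_pF~.
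\end{equation}
If $\tau_{i+1}\le\tau_i+1$, this follows from proper discontinuity. Otherwise, the flow line misses $\WH^{\rm thick}$ during $[\tau_i+1,\tau_{i+1})$, so it stays in one horoball $H_q$. The closure of $H_q$ meets both $h_i\varphi^1(K)$ and $h_{i+1}K$. By local finiteness, $h_i^{-1}q$ and $h_{i+1}^{-1}q$ lie in a fixed finite set of parabolic points. This proves \eqref{eq:pieces}.

{\bf Step 2. Drift and error of a concatenation.} Mark the data of $\mathbf s^i$ with a superscript $i$. Composing the maps \eqref{eq:normalform} gives $\alpha(\mathbf s)=\sum_i\alpha(\mathbf s^i)$ and
\[u'=\sum_iB^0\cdots B^{i-1}(u')^i~,\qquad u=\sum_i(A^{M-1})^{-1}\cdots(A^{i+1})^{-1}u^i~.\]
By Lemma~\ref{lem:segments}, $\|A^{-1}\|$ and $\|B\|$ are bounded over all $K$-segments, and are at most $\frac12$ for all sufficiently long ones. All pieces but the last have length at least $1$. So the norms of the products above decay geometrically in the number of factors. Put $E(\mathbf s):=\max_ie(\mathbf s^i)$. We conclude that there is $C'$, depending only on $K$, such that every run of consecutive pieces of $\mathbf s$ has error at most $C'E(\mathbf s)$.

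{\bf Step 3. Conclusion.} Let $(\mathbf s_k)$ be escaping, and put $E_k:=E(\mathbf s_k)$, so that $e_k\le C'E_k$. After passing to a subsequence, there are two cases.

Suppose that $(E_k)$ is bounded. Then $u_k$ and $u_k'$ are bounded, and $\gamma_k(-u_k)=\alpha_k\nu_{z_k}+u_k'$. Properness of the action on $V$ forces $|\alpha_k|\to\infty$. By Lemma~\ref{lem:lower}, $\alpha_k\to+\infty$.

Suppose that $E_k\to\infty$, and let $\mathbf r_k$ be a piece of $\mathbf s_k$ with error $E_k$. The sequence $(\mathbf r_k)$ is escaping. So \eqref{eq:pieces} and Lemma~\ref{lem:cusp} give $\alpha(\mathbf r_k)/E_k\to+\infty$. The pieces before $\mathbf r_k$ form a run, as do those after it. By Step 2 and Lemma~\ref{lem:lower}, each of these two runs has drift at least $-CC'E_k$. Hence $\alpha_k/E_k\to+\infty$.

In both cases, $\alpha_k/e_k\to+\infty$.
\end{proof}

\end{document}
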